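\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\sA}{\mathcal A}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Gr}{\mathrm{Gr}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Rind}{Rind}

\title{On the May Spectral Sequence at Every Prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the $E_2$ page of the May spectral sequence as an algebra, at every prime and in all dimensions.
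We give a basis, a set of multiplicative generators, and a rule which decides whether a product of basis elements is nonzero in an associated graded algebra.
We deduce that the $E_2$ page for each $\sA(n)$ is Cohen--Macaulay.
At the prime 2 our generators are those conjectured by May, and the product rule shows that there are no nilpotents, as conjectured by Lin.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Many computations of stable homotopy groups begin with the cohomology of the mod $p$ Steenrod algebra $\sA$. The classical way to reach it is the spectral sequence of May \cite{May64,May66},
$$E_2=H^*(E^0\sA)\Longrightarrow H^*(\sA).$$
Its differentials are derivations, so one wants to know $E_2$ as an algebra.

At the prime 2, May conjectured that $E_2$ is generated by classes $b_{ij}$ and $h_{S,T}$. Lin \cite{Lin} added a conjectural list of relations and the conjecture that $E_2$ is nilpotent free. He verified all three conjectures, with the help of a computer, in a subalgebra $HX_7$.

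At odd primes May computed $E_2$ in a range. The part coming from the reduced powers is the colimit of the rings $H^*(U_1,\F_p)$, where $U_1$ is the first Frobenius kernel of the group of unitriangular $n\times n$ matrices. These rings are known when $p$ is large compared with $n$, by Friedlander and Parshall \cite{FP} and Drupieski, Nakano and Ngo \cite{DNN}. For the Steenrod algebra, however, $p$ is fixed and $n$ tends to infinity.

We treat all primes and all dimensions, including the classes dual to the Milnor primitives. The answer is given in terms of certain sequences of partitions, which we call \emph{patterns}. They are defined in Section \ref{sec:patterns} by elementary conditions modulo $p$, as are the terms \emph{restricted}, \emph{primitive} and \emph{compatible}.

\begin{theorem}[Theorems \ref{thm:basis}, \ref{thm:gen}, \ref{thm:prod} and \ref{thm:CM}]
Let $p$ be any prime. Then $H^*(E^0\sA)$ has a basis $\{e_\Lambda\}$ indexed by the patterns, and the following hold.
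\begin{enumerate}
\item The algebra is generated by the $b_{ij}$ and the $e_\Lambda$ with $\Lambda$ restricted and primitive.
\item In the associated graded algebra of a multiplicative filtration, $e_\Lambda e_{\Lambda'}$ is a nonzero multiple of $e_{\Lambda+\Lambda'}$ if $\Lambda$ and $\Lambda'$ are compatible, and is zero otherwise.
\item The subalgebra corresponding to each $\sA(n)$ is Cohen--Macaulay.
\end{enumerate}
\end{theorem}

For $p=2$, part (1) gives May's conjecture and part (2) gives Lin's conjecture on nilpotents. It follows that the relations are exactly the identities which hold on square-zero triangular matrices (Theorem \ref{thm:two}).

The theorem falls short of a presentation in closed form. We do not compute the nonzero scalars in (2) or the terms of lower filtration, and we do not claim that the generating set is minimal for odd $p$. Nor do we check that Lin's particular list of relations is complete.

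Our starting point is a polynomial algebra with a derivation $\partial$ satisfying $\partial^p=0$, which replaces May's complex and equals it when $p=2$. It is suggested by the complexes of Troesch \cite{Tr} and the one-parameter subgroups of Suslin, Friedlander and Bendel \cite{SFB}. We filter it by highest weights, in the manner of Grosshans \cite{Gro}. The pieces are tensor products of skew Schur modules, which we realize on configuration varieties as Magyar does \cite{Mag}. Their cohomology and products are then computed one Grassmannian at a time.

\section{The $E_2$ Page of the May Spectral Sequence}
In this section we construct the complex, state the results and specialize them to the prime 2. We write $\F=\F_p$.

\subsection{The associated graded algebra of the Steenrod algebra}
Let $p$ be odd. By \cite{May64}, $E^0\sA$ is the restricted enveloping algebra of a graded Lie algebra with basis $P^i_j$, $Q_k$ ($i,k\ge0$, $j>0$). The restriction vanishes on the $P^i_j$, and the nonzero brackets are
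$$[P^{k+l}_j,P^k_l]=P^k_{j+l},\qquad [P^k_j,Q_k]=Q_{k+j}.$$
Let $\mathcal B_n$ be generated by the $P^i_j$ with $i+j<n$ and the $Q_k$ with $k<n$. This is the subalgebra corresponding to $\sA(n-1)$.

Let $W$ have basis $R_{01},\dots,R_{0n}$, let $E_{ij}$ be the matrix units, and let $U\subset GL(W)$ be the upper unitriangular group. Sending $P^i_j$ to $-E_{i+1,i+j+1}$ identifies $\mathcal B_n$ with the semidirect product of $\bigwedge W^*$ and the restricted enveloping algebra of $\operatorname{Lie}U$. The grading by the number of $Q$'s leaves no room for differentials or extensions in the Hochschild--Serre spectral sequence. Hence, with the usual convention that the $R_{0j}$ are even, there is an isomorphism of algebras
\begin{equation}\label{eq:B}
H^*(\mathcal B_n)\cong\bigoplus_q H^{*-q}(U_1,S^qW).
\end{equation}

\subsection{A commutative model for the cohomology of $E^0\sA$}
Now let $p$ be any prime. A \emph{$p$-complex} is a graded vector space $C$ with an operator $\partial$ of degree 1 such that $\partial^p=0$. Equivalently, it is a graded representation of the group scheme $\alpha_p$. Tensor products use the Leibniz rule without signs. We let $HC$ be the cohomology of
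$$\cdots\to C_0\xrightarrow{\partial}C_1\xrightarrow{\partial^{p-1}}C_p\xrightarrow{\partial}C_{p+1}\to\cdots,$$
with $C_0$ in position zero.

We write $\simeq$ for isomorphism in the stable category, in which free $\F[\partial]/\partial^p$-modules are zero. This category is tensor triangulated and $H^sC=\Hom(\F,C[s])$. A line in degree $ps/2$ is $\F[-s]$, and there are no nonzero maps $\F[-s]\to\F[-t]$ for $s\ne t$.

Let $\St$ be the free $p$-complex on a generator $y$ of degree 0. For $0<i<p$ the complex $\bigwedge^i\St$ is free, being a summand of $\St^{\otimes i}$. Also $\bigwedge^p\St=\F[1-p]$.

\begin{lemma}[Troesch \cite{Tr}]\label{lem:troesch}
If $p\nmid m$, then $S^m\St$ is free. If $p\mid m$, it is the direct sum of $\F y^m$ and a free complex.
\end{lemma}
\begin{proof}
For $m>0$ the Koszul complex gives $S^m\St\simeq S^{m-p}\St$, where negative symmetric powers are zero. If $p\mid m$, the cycle $y^m$ spans the degree zero part and therefore splits off.
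\end{proof}

\begin{definition}
Let $X_n$ be the polynomial algebra on generators $R_{0j}$ ($1\le j\le n$) of degree 0 and $R^{(r)}_{ij}$ ($1\le i<j\le n$, $0<r<p$) of degree $r$. Put $R_{ij}=R_{ij}^{(1)}$ and $R^{(p)}_{ij}=0$, and define a derivation by
$$\partial R_{0j}=-\sum_{0<k<j}R_{0k}R_{kj},\qquad
\partial R^{(r)}_{ij}=R^{(r+1)}_{ij}-\sum_{i<k<j}R^{(r)}_{ik}R_{kj}.$$
Let $X=\bigcup X_n$, and let $b_{ij}$ be the class of $R_{ij}^p$ for $0\le i<j$.
\end{definition}

The derivation preserves the \emph{multidegree} $(d_1,d_2,\dots)$, where a generator with indices $ij$ has $d_k=1$ for $i<k\le j$ and $d_k=0$ otherwise. The multidegree determines the internal degree and the May filtration.

\begin{proposition}
We have $\partial^p=0$, and $HX\cong H^*(E^0\sA)$ as algebras. A class in $H^sX$ has homological degree $s+d_1$.
\end{proposition}
\begin{proof}
For $p=2$, $X$ is May's complex in the notation of \cite[\S2.2]{Lin}. Let $p$ be odd. Write $X_n=X'\otimes S(W)$, where $X'$ is generated by the $R^{(r)}_{ij}$ with $i\ge1$. Then $X'$ is the coordinate ring of the scheme of maps
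$$g:\alpha_p\to U_1,\qquad g(t)=1+\sum_{0<r<p}R^{(r)}t^r/r!.$$
For a $U_1$-module $M$, let $\tau\in\alpha_p$ act on the $M$-valued functions $f\in X'\otimes M$ by
$$(\tau f)(g)=g(\tau)^{-1}f\bigl(g(\,\cdot+\tau)g(\tau)^{-1}\bigr).$$
For $M=S(W)$ the derivative of this action is $\partial$, so $\partial^p=0$.

Substitute $u_i=g(\tau_1+\dots+\tau_{i-1})g(\tau_1+\dots+\tau_i)^{-1}$ in a cochain $c(u_1,\dots,u_s)$. This gives a natural multiplicative chain map from $C^*(U_1,M)$ to the degree zero part of $C^*(\alpha_p,X'\otimes M)$. Computing the target with the periodic resolution, we get a map
$$H^*(U_1,M)\to H^*(X'\otimes M).$$
On $H^0$ it is the identity of $M^{U_1}$.

For the injective module $M=\F[U_1]$, the substitution $(g,v)\mapsto g(t)v$ identifies $X'\otimes M$ with the coordinate ring of all maps $\alpha_p\to U_1$, with the translation action. This is a tensor power of $S(\St)/(y^p)$, which is stably $\F$ by Lemma \ref{lem:troesch}. By dimension shifting the map is an isomorphism for all $M$. Now use \eqref{eq:B} and pass to the colimit.
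\end{proof}

By Lemma \ref{lem:troesch}, $(\partial y)^p$ is a boundary, and hence so is $(\partial f)^p$ for each $f\in X$. Taking $f=R^{(r)}_{ij}$ and using induction on $r$, we find that
\begin{equation}\label{eq:frob}
[f^p]\text{ is a polynomial in the }b_{ij}\text{ for every }f\in X.
\end{equation}

\subsection{Patterns}\label{sec:patterns}
Let $\kappa,\lambda$ be partitions with $m$ parts, zeros allowed, and let $\kappa^t,\lambda^t$ be their transposes. The \emph{columns} of $\kappa/\lambda$ are the points $(\lambda^t_j,\kappa^t_j)$, with \emph{heights} $h_j=\kappa^t_j-\lambda^t_j$.

\begin{definition}
A \emph{reading} of $\kappa/\lambda$ is a weakly decreasing shuffle of the sequences $(\kappa_i)$ and $(\lambda_i)$ such that every initial segment, with $a$ parts from $\lambda$ and $b$ parts from $\kappa$, satisfies $0\le b-a\le p$. Equivalently, it is a lattice path from $(0,0)$ to $(m,m)$ in this strip which passes through all the columns.

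The parts $\kappa_i$ and $\lambda_i$ have \emph{colors} $\kappa_i-i$ and $\lambda_i-i$ in $\mathbb Z/p$. Start with the empty set of colors and follow the reading. Insert the color of each part of $\kappa$ and delete the color of each part of $\lambda$. We call $\kappa/\lambda$ \emph{admissible} if it has a reading in which each color to be inserted is absent and each color to be deleted is present.

In that case, consider a part of color $x$, and let $O$ be the set of other colors present when it is read. Its \emph{defect} is
$$\delta=\sum_{r\in O}\overline{\pm(r-x)}-\binom{|O|+1}{2}.$$
Here the bar denotes the residue in $\{1,\dots,p-1\}$, and the sign is $+$ for parts of $\kappa$ and $-$ for parts of $\lambda$. Put
$$s(\kappa/\lambda)=\frac1p\Bigl(\sum_jh_j(h_j-1)+\sum_{\text{parts}}\delta\Bigr).$$
\end{definition}

\begin{definition}
Let $\Lambda=(\lambda^1,\lambda^2,\dots)$ be a sequence of partitions, almost all empty. Its $k$-th \emph{step} is $(M,\lambda^{k+1})/\lambda^k$, where the new first part $M$ satisfies
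\begin{equation}\label{eq:M}
M\ge\max(\lambda^k_1,\lambda^{k+1}_1),\qquad M\equiv|\lambda^k|-|\lambda^{k+1}|\pmod p.
\end{equation}
We call $\Lambda$ a \emph{pattern} if $\lambda^1$ has at most one row and all steps are admissible.
\end{definition}

A \emph{path} is a sequence $\gamma=(\gamma_1,\gamma_2,\dots)$ of nonnegative integers, almost all zero, with $\gamma_1\le1$ and $-1\le\gamma_{k+1}-\gamma_k\le p-1$. Paths form a distributive lattice under the termwise order. The \emph{columns} of $\Lambda$ are the nonzero sequences $((\lambda^k)^t_j)_{k\ge1}$. For a pattern they form a chain of paths, with repetitions. We add partitions row by row and identify $\gamma$ with the sequence of one-column partitions of heights $\gamma_k$. Then $\Lambda$ is the sum of its columns.

If the columns of two patterns $\Lambda,\Lambda'$ together form a chain, then the $k$-th steps of $\Lambda$, $\Lambda'$ and $\Lambda+\Lambda'$ have a common reading.

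\begin{definition}
Patterns $\Lambda,\Lambda'$ are \emph{compatible} if their columns together form a chain, $\Lambda+\Lambda'$ is a pattern, and in a common reading of each step every defect of $\Lambda+\Lambda'$ is the sum of the corresponding defects of $\Lambda$ and $\Lambda'$.

A pattern is \emph{restricted} if $\lambda^k_i-\lambda^k_{i+1}<p$ for all $k,i\ge1$. It is \emph{primitive} if $\{k:\lambda^k\ne\emptyset\}$ is a nonempty interval and it is not the sum of two nonzero compatible patterns.
\end{definition}

The choice of $M$ affects neither colors nor defects. Theorem \ref{thm:skew} shows that admissibility, $s$ and compatibility do not depend on $m$ or on the reading.

We order sequences of partitions by comparing them at the last index where they differ, using the lexicographic order on partitions. This total order is compatible with addition.

\begin{theorem}\label{thm:basis}
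The algebra $HX$ has an increasing multiplicative filtration indexed by sequences of partitions. The quotient at $\Lambda$ is zero unless $\Lambda$ is a pattern. For a pattern it is spanned by one nonzero class $e_\Lambda$, of multidegree $(|\lambda^k|)_k$ and homological degree
$$|\lambda^1|+\sum_k s\bigl((M,\lambda^{k+1})/\lambda^k\bigr).$$
The $e_\Lambda$ with $\lambda^k=\emptyset$ for $k>n$ form a basis of $HX_n$.
\end{theorem}

We fix homogeneous lifts $e_\Lambda\in HX$. The results below hold for every choice. Theorems \ref{thm:basis}--\ref{thm:CM} are proved in Section \ref{sec:filt}.

\subsection{The generators and the relations of $H^*(E^0\sA)$}

\begin{theorem}\label{thm:gen}
As a module over $\F[b_{ij}]$, $HX$ is generated by the $e_\Lambda$ with $\Lambda$ restricted. As an algebra, it is generated by the $b_{ij}$ and the $e_\Lambda$ with $\Lambda$ restricted and primitive.
\end{theorem}

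\begin{theorem}\label{thm:prod}
Suppose that the columns of the patterns $\Lambda,\Lambda'$ together form a chain. Then $e_\Lambda e_{\Lambda'}$ is nonzero in the quotient at $\Lambda+\Lambda'$ if and only if $\Lambda$ and $\Lambda'$ are compatible.

The filtration has a multiplicative refinement whose associated graded algebra $\gr HX$ has basis $\{e_\Lambda\}$ and satisfies, for all patterns $\Lambda,\Lambda'$,
$$e_\Lambda e_{\Lambda'}\in\begin{cases}\F^\times e_{\Lambda+\Lambda'}&\text{if $\Lambda,\Lambda'$ are compatible},\\ \{0\}&\text{otherwise}.\end{cases}$$
\end{theorem}

\begin{theorem}\label{thm:CM}
The algebra $HX_n$ is Cohen--Macaulay of dimension
$$\sum_{k=1}^n\min\bigl(1+(k-1)(p-1),\,n+1-k\bigr).$$
\end{theorem}

\begin{example}
Let $p$ be odd and $n=2$. The restricted patterns are $((q),\emptyset)$ for $q<p$ and $((q),(q+1))$ for $q\le p-2$. They give the classes usually called $a_0^q$ and $h_0a_1^q$. The first step of the latter pattern has defects $(0,p-2-q,q,0)$. The sum of two such patterns is a pattern only if $q+q'=p-2$, and then its defects are $(0,p-2,p-2,0)$. So $h_0a_1^q\cdot h_0a_1^{q'}\ne0$ exactly when $q+q'=p-2$.
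\end{example}

\subsection{Nilpotent freeness at the prime 2}
Let $p=2$. Suppose that $S=\{s_1<\dots<s_m\}$ and $T=\{t_1<\dots<t_m\}$ partition an interval of nonnegative integers, with $s_i<t_i$ and $s_{i+1}<t_i$. Let $h_{S,T}$ be the class of $\det(R_{s_it_j})$, where $R_{ij}=0$ for $i\ge j$. These classes and the $b_{ij}$ with $j-i\ge2$ are known to be indecomposable; see \cite{May64} and \cite[\S2.3]{Lin}.

\begin{theorem}\label{thm:two}
Let $p=2$. The $h_{S,T}$ and the $b_{ij}$ with $j-i\ge2$ form a basis of the indecomposables of $HX$, and $HX$ is nilpotent free. A polynomial in these classes is zero if and only if the corresponding polynomial in the $R_{ij}$ vanishes on all strictly upper triangular matrices $R$ over $\overline\F_2$ with $R^2=0$.
\end{theorem}
\begin{proof}
Suppose that $\kappa/\lambda$ has a reading. Up to a shift, the complex $L(\kappa/\lambda)$ of Section \ref{sec:skew} is $\bigotimes_iS^{m_i}\St$, where $m_i$ counts the columns of height one in row $i$. By Lemma \ref{lem:troesch} and Theorem \ref{thm:skew}, admissibility means that all $m_i$ are even. In a step, $\sum m_i$ is even by \eqref{eq:M}. So a chain of paths is a pattern exactly when, for all $k,i\ge1$, an even number of its members have $\gamma_k=\gamma_{k+1}=i$.

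All defects vanish, because $|O|\le1$. Thus two patterns are compatible whenever their columns form a chain. If $x\ne0$ has leading term $e_\Lambda$, then $x^2$ has leading term $e_{2\Lambda}$, and so $HX$ is nilpotent free.

In a restricted pattern no two columns take the same positive value at the same index. Each column is therefore a pattern. A primitive restricted pattern is then a single path $\gamma$ which leaves $0$, moves by $\pm1$, and returns to $0$ once; here $\gamma_0=0$. Recording the ascents $S$ and descents $T$ gives a bijection with the pairs above, and $h_{S,T}$ has multidegree $\gamma$. The only generator in Theorem \ref{thm:gen} with this multidegree is $e_\gamma$. Hence $h_{S,T}\equiv e_\gamma$ modulo decomposables. Since $b_{i,i+1}$ is a square and the listed classes have distinct multidegrees, they form a basis of the indecomposables.

Finally, $\partial R=R^2$, so boundaries vanish on square-zero matrices. If a cycle $f$ vanishes there, the Nullstellensatz gives $f^m=\sum g_{ij}\partial R_{ij}$. Then $f^{2m}=\partial\sum g_{ij}^2R_{ij}\partial R_{ij}$, so $[f]$ is nilpotent and hence zero.
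\end{proof}

\section{Skew Schur Modules and Grassmannians}\label{sec:skew}
In this section we compute the cohomology and the products of the skew Schur modules of $\St$.

\subsection{Representations of general linear groups}
Let $\nabla_\lambda$ be the induced module of $GL_m$ with highest weight $\lambda$. Thus $\nabla_{(q)}=S^q$ and $\nabla_{\omega_i}=\bigwedge^i$, where $\omega_i$ is the column of height $i$. For a module $Y$, let $Y^\lambda$ be its space of highest weight vectors of weight $\lambda$. We use the following facts from \cite[II.4--II.6]{Jan}.

\begin{enumerate}
\item[(A)] Modules with a good filtration, meaning one with quotients $\nabla_\lambda$, are closed under tensor products and restriction to Levi subgroups. On them $Y\mapsto Y^\lambda$ is exact and counts the multiplicity of $\nabla_\lambda$. Let $Y_{\le\lambda}$ be the largest submodule whose weights are lexicographically at most $\lambda$. It has a good filtration, and $Y_{\le\lambda}/Y_{<\lambda}\cong Y^\lambda\otimes\nabla_\lambda$ naturally.
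\item[(B)] Let $\nu$ be a weight, put $z_i=\nu_i-i$, and suppose that $z_j-z_i<p$ whenever $i<j$. If two $z_i$ coincide, derived induction from the Borel subgroup gives $\Rind\nu=0$. Otherwise $\Rind\nu=\nabla_\sigma[-l]$, where $(\sigma_i-i)$ is the decreasing rearrangement of $z$ and $l=\#\{i<j:z_i<z_j\}$. This follows from Kempf vanishing by repeated use of \cite[II.5.4]{Jan}.
\item[(C)] If $\nu_1-\nu_m\le p-m+1$, then $\nabla_\nu$ is simple and equals the Weyl module, so there are no extensions between such modules. In an indecomposable module, the highest weights $\nu$ of the composition factors all have the same size $|\nu|=\sum\nu_i$ and the same multiset of residues $\nu_i-i$ modulo $p$.
\end{enumerate}

Let $P=S(\St\otimes\F^m)=\F[\partial^ry_i:0\le r<p,\ 1\le i\le m]$. Choose, for each column $(a,b)$ of $\kappa/\lambda$, a minor of size $b-a$ of the matrix $(\partial^ry_i)_{a<i\le b}$, and multiply these minors. The \emph{skew Schur module} $L(\kappa/\lambda)\subset P$ is the span of all such products. It is zero if there is no reading.

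\begin{lemma}\label{lem:hw}
There are isomorphisms of $p$-complexes $(\nabla_\lambda\otimes P)^\kappa\cong L(\kappa/\lambda)$, compatible with multiplication in $P$ and the Cartan products $\nabla_\lambda\otimes\nabla_{\lambda'}\to\nabla_{\lambda+\lambda'}$.
\end{lemma}
\begin{proof}
Take the coefficient of the highest weight vector of $\nabla_\lambda$. This functional is multiplicative and generates $\nabla_\lambda^*$ under the unitriangular group. It therefore embeds $(\nabla_\lambda\otimes P)^\kappa$ in $P$, multiplicatively. For $\lambda=\omega_a$ and $\kappa=\omega_b$, the coproduct $\bigwedge^b\to\bigwedge^a\otimes\bigwedge^{b-a}$ shows that the image contains the minors. So in general the image contains $L(\kappa/\lambda)$.

By (A) and Pieri's rule, the dimension of the source is the number of semistandard tableaux of shape $\kappa/\lambda$ with $p$ letters. The products of minors indexed by these tableaux have distinct leading monomials for a diagonal term order. Hence the image equals $L(\kappa/\lambda)$.
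\end{proof}

Fix a reading, with points $(a_t,b_t)$ for $0\le t\le2m$ and parts $c_1\ge\dots\ge c_{2m}$, and put $c_{2m+1}=0$. Let $Z$ be the variety of sequences $(\cQ_t)$ of quotients of $\St$, of ranks $b_t-a_t$, such that the smaller of any two neighbors is a quotient of the larger. It is a tower of projective bundles of dimension $m(p-1)$. Put
$$\cL=\bigotimes_{t\ge1}(\det\cQ_t)^{c_t-c_{t+1}}.$$

\begin{lemma}\label{lem:BW}
We have $R\Gamma(Z,\cL)=L(\kappa/\lambda)$, compatibly with products of shapes having the given reading.
\end{lemma}
\begin{proof}
We use the following theorem \cite{LLM}. For any word $i_1\cdots i_l$, not necessarily reduced, the Bott--Samelson variety consists of sequences of complete flags $F^1,\dots,F^l$ such that $F^j$ differs from $F^{j-1}$ at most in its member of rank $i_j$, with $F^0$ fixed. In any characteristic, a product of nonnegative powers of the Pl\"ucker bundles of these members has no higher cohomology, and its sections are spanned by products of Pl\"ucker coordinates.

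Concatenate reduced words for the longest elements of $\Sigma_{h}\times\Sigma_{p-h}$, for $h=b_t-a_t$ and $t=0,\dots,2m-1$. The flag at the end of block $t$ supplies $\cQ_t$ and $\cQ_{t+1}$. The resulting map $f$ to $Z$ is composed of flag bundles and fiberwise Bott--Samelson resolutions of flag varieties. Thus $Rf_*\cO=\cO$ by \cite[II.14.15]{Jan}. Every letter occurs in block 0, so $f^*\cL$ is a bundle of the stated kind. Hence $\cL$ has no higher cohomology and its sections are spanned by products of Pl\"ucker coordinates.

Now take $m$ general linear forms on $\St$, and let $\cQ_t$ be defined by those with $a_t<i\le b_t$. This gives a rational map $(\mathbb P^{p-1})^m\dashrightarrow Z$. It is generically injective, since the $i$-th form spans the intersection of the $\cQ_t^*$ with $a_t<i\le b_t$. By dimension it is dominant. It pulls the Pl\"ucker coordinates back to the minors, which proves the lemma.
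\end{proof}

\subsection{Bundles on Grassmannians}
The group $\alpha_p\rtimes\mathbb G_m$ acts on $\St$ and on all the varieties in this section. For such a variety $Z$, let $\cT(Z)$ be the bounded derived category of equivariant coherent sheaves, modulo the thick subcategory generated by all $\St\otimes\mathcal F$. By the projection formula, tensor products, pullbacks, direct images and their adjunctions descend to these quotients. For a point we get the stable category of finite-dimensional $p$-complexes.

Let $\Gr_h$ be the Grassmannian of rank $h$ quotients $\cQ$ of $\St$, and put $\cT_h=\cT(\Gr_h)$. Pulling back to the two-step flag variety and pushing forward gives functors $\Theta^\pm:\cT_h\to\cT_{h\pm1}$, which commute with $R\Gamma$.

A dominant weight $\nu$ of $GL_h$ is \emph{small} if $\nu_1-\nu_h\le p-h$. It lies in the \emph{positive box} if all $\nu_i\in[0,p-h]$, and in the \emph{negative box} if all $\nu_i\in[h-p,0]$. Write $V_\nu=\nabla_\nu(\cQ)$. To the expression $V_\nu[-s]$ we assign the \emph{charge} $(h-1)|\nu|+ps$.

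\begin{lemma}\label{lem:moves}
The following hold for dominant $\nu$.
\begin{enumerate}
\item If $\nu_1-\nu_h=p-h+1$, then $V_\nu=0$ in $\cT_h$. If $\nu$ is small and $h>0$, then
$$V_\nu\cong V_{\bar\nu}[1-h],\qquad\bar\nu=(\nu_2-1,\dots,\nu_h-1,\nu_1-p+h-1).$$
\item For $\nu$ in the positive box and $h<p$, we have $\Theta^+V_\nu=V_{(\nu,0)}$. This is zero if $\nu_1=p-h$.
\item For $\nu$ in the negative box and $h>0$, $\Theta^-V_\nu$ is $V_{(\nu_2,\dots,\nu_h)}$ if $\nu_1=0$ and is zero otherwise.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) On the complete flag bundle of $\cQ$, let $\cO(1)$ be the rank one quotient. The Koszul complex of $\St\to\cO(1)$ gives
$$\cO(p)\cong\textstyle\bigwedge^p\St\otimes\cO[p-1]\cong\cO.$$
So the line bundles of weights $\nu$ and $\nu-(p,0,\dots,0)$ are isomorphic. Push them forward using (B).

(2) This is Kempf vanishing, followed by (1).

(3) Let $\mathcal N$ be the kernel of the map from $\cQ$ to its quotient of rank $h-1$. Restriction to $GL_1\times GL_{h-1}$ filters the pullback of $V_\nu$ by bundles $\mathcal N^{-i}\otimes\mathcal F_i$, where $-\nu_1\le i\le-\nu_h$ and $\mathcal F_i$ comes from $\Gr_{h-1}$. The fibers over $\Gr_{h-1}$ are $\mathbb P^{p-h}$, and $\mathcal N$ restricts to $\cO(1)$ on them. Only $i=0$ contributes. This term occurs when $\nu_1=0$, and then it is the subbundle $V_{(\nu_2,\dots,\nu_h)}$.
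\end{proof}

We call $\nu\mapsto\bar\nu$ \emph{rotation}. It is a form of the staircase complex of Fonarev \cite{Fon}. Rotation lowers the largest of the numbers $\nu_i-i$ by $p$, and the isomorphism in (1) preserves charge. By rotations and their inverses, every small weight can be moved to a unique weight in either box.

\begin{lemma}\label{lem:maps}
Let $\nu',\nu'',\nu$ be small.
\begin{enumerate}
\item If there is a nonzero map $V_{\nu'}[-s']\otimes V_{\nu''}[-s'']\to V_\nu[-s]$ in $\cT_h$, then the third charge is the sum of the first two.
\item If $|\nu'|+|\nu''|=|\nu|$, then every map $V_{\nu'}\otimes V_{\nu''}\to V_\nu$ in $\cT_h$ is induced by a map of $GL_h$-modules.
\item If the three weights lie in the same box, then every nonzero map of modules $\nabla_{\nu'}\otimes\nabla_{\nu''}\to\nabla_\nu$ is a split surjection.
\end{enumerate}
\end{lemma}
\begin{proof}
We argue as in the construction of fusion rings \cite{GM}. Consider the direct sums of modules $\nabla_\sigma$ with $\sigma$ small and modules $N$ with $N(\cQ)=0$ in $\cT_h$. This class is closed under summands and twists by $\det^{\pm1}$. It is closed under tensoring with the standard module, by Pieri's rule, (C) and Lemma \ref{lem:moves}(1). Up to a twist, every small $\nabla_\sigma$ is a summand of a tensor power of the standard module, as one sees by adding one square at a time inside the positive box. Hence the class contains $N=\nabla_{\nu'}^*\otimes\nabla_{\nu''}^*\otimes\nabla_\nu$.

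The maps in (1) form the group $H^{s'+s''-s}R\Gamma(N(\cQ))$. Let $\nabla_\sigma$ be a small summand of $N$, so that $|\sigma|=|\nu|-|\nu'|-|\nu''|$. Rotate $\sigma$ into the negative box and apply $\Theta^-$ repeatedly. We find that $R\Gamma(V_\sigma)\simeq0$ unless $\sigma$ rotates to zero. In that case $R\Gamma(V_\sigma)\simeq\F[-j]$ with $pj=(h-1)|\sigma|$. This proves (1). If $|\sigma|=0$, only $\sigma=0$ contributes, which proves (2).

For (3), take the positive box. The numbers $\nu_i+h-i$ lie in $[0,p-1]$, so no other partition of the same size has the same residues. By (C), the component of $\nabla_{\nu'}\otimes\nabla_{\nu''}$ in the block of $\nabla_\nu$ is a sum of copies of $\nabla_\nu$. The negative box is dual.
\end{proof}

\subsection{The cohomology and the products}

\begin{theorem}\label{thm:skew}
\begin{enumerate}
\item If $\kappa/\lambda$ is admissible, then $L(\kappa/\lambda)\simeq\F[-s(\kappa/\lambda)]$. Otherwise $L(\kappa/\lambda)\simeq0$. Any reading may be used to decide this and to compute $s$.
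\item Suppose that $\kappa'/\lambda'$, $\kappa''/\lambda''$ and their sum $\kappa/\lambda$ are admissible and have a common reading. Then
$$HL(\kappa'/\lambda')\otimes HL(\kappa''/\lambda'')\to HL(\kappa/\lambda)$$
is nonzero if and only if $\delta'+\delta''=\delta$ at every part.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) We may assume that there is a reading. On the variety of initial sequences $(\cQ_0,\dots,\cQ_t)$, take the product of the factors of $\cL$ with index at most $t$. Let $\cE_t$ be its direct image on $\Gr_h$, where $h=b_t-a_t$. By flat base change and Lemma \ref{lem:BW},
$$\cE_0=\F,\qquad\cE_{t+1}=\Theta^\pm\cE_t\otimes(\det\cQ)^{c_{t+1}-c_{t+2}},\qquad\cE_{2m}=L(\kappa/\lambda).$$
The sign is $+$ if $c_{t+1}$ is a part of $\kappa$.

We claim that $\cE_t=0$ if an insertion or deletion has failed by time $t$. Otherwise we claim that $\cE_t\cong V_\nu[-s]$ with $\nu$ small, and that the colors present are the residues of
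$$z_i=c_{t+1}-a_t+\nu_i-i.$$
These residues are unchanged by rotation. The twist by the determinant compensates for the change from $c_{t+1}$ to $c_{t+2}$. So it remains to examine $\Theta^\pm$.

Suppose that the next part belongs to $\kappa$. Its color is $x=c_{t+1}-b_t-1$. Rotate $\nu$ into the positive box, so that $z_i-x=\nu_i+h+1-i\in[1,p]$. The color $x$ is present exactly when $\nu_1=p-h$, and then $\Theta^+V_\nu=0$. Otherwise $\Theta^+$ inserts $x$, and the defect is $|\nu|$.

Suppose that the next part belongs to $\lambda$. Its color is $x=c_{t+1}-a_t-1$. Rotate $\nu$ into the negative box, so that $x-z_i=i-1-\nu_i\in[0,p-1]$. The color $x$ is absent exactly when $\nu_1<0$, and then $\Theta^-V_\nu=0$. Otherwise $\Theta^-$ deletes $x$, and the defect is $-|\nu|$.

This proves the claim. In both cases the charge increases by the defect, and each twist by $\det\cQ$ increases it by $h(h-1)$. The final charge is $ps$, which gives the formula for $s$.

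(2) Multiplication of line bundles gives maps $\mu_t:\cE'_t\otimes\cE''_t\to\cE_t$. The map $\mu_0$ is an isomorphism, and $\mu_{2m}$ is the product in question. Up to a twist, $\mu_{t+1}$ is the composite
$$\Theta^\pm\cE_t'\otimes\Theta^\pm\cE_t''\to\Theta^\pm(\cE_t'\otimes\cE_t'')\xrightarrow{\Theta^\pm\mu_t}\Theta^\pm\cE_t.$$
So $\mu_t=0$ implies $\mu_{t+1}=0$. Assume that $\mu_t\ne0$. We show that $\mu_{t+1}\neq0$ if and only if the next defects add.

Rotate the three weights into the box used in (1). By Lemma \ref{lem:maps}(1), the charges add at time $t$. If $\mu_{t+1}\ne0$, they also add at time $t+1$. The contributions of the twists always add, so the defects add.

Conversely, suppose that the defects add. Then $|\nu'|+|\nu''|=|\nu|$, and hence $s'+s''=s$. By Lemma \ref{lem:maps}(2), $\mu_t$ comes from a nonzero map of modules $f:\nabla_{\nu'}\otimes\nabla_{\nu''}\to\nabla_\nu$. It is surjective because its target is simple.

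For $\Theta^+$, the next map comes from the map of $GL_{h+1}$-modules induced by $f$. This is nonzero because the evaluation maps $\nabla_{(\sigma,0)}\to\nabla_\sigma$ are surjective. For $\Theta^-$, the next map comes from the restriction of $f$ to the parts of $GL_1$-weight zero. This is surjective because all the $GL_1$-weights are nonpositive. In either case the three new weights lie in one box, so $\mu_{t+1}$ is a split surjection by Lemma \ref{lem:maps}(3). Its target is nonzero since $\cE_{2m}\ne0$.
\end{proof}

Remove rim $p$-hooks from a partition $\lambda$ until its $p$-core is reached, and let $\epsilon(\lambda)\in\mathbb Z/2$ be the sum of their leg lengths. This is independent of the choices. For a primitive complex $p$-th root of unity $\zeta$, the skew Schur function $s_{\kappa/\lambda}(1,\zeta,\dots,\zeta^{p-1})$ is zero unless $\kappa/\lambda$ is a horizontal strip of $p$-ribbons. In that case the cores agree and the value is $(-1)^{\epsilon(\kappa)+\epsilon(\lambda)}$ \cite[I.5, Ex.~24]{Mac}. This value is $\sum_i\zeta^i\dim L(\kappa/\lambda)_i$. The same sum is $0$ for a free complex and $(-1)^s$ for $\F[-s]$. Thus the admissible shapes are the horizontal ribbon strips, and they satisfy
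\begin{equation}\label{eq:parity}
\operatorname{core}\kappa=\operatorname{core}\lambda,\qquad s(\kappa/\lambda)\equiv\epsilon(\kappa)+\epsilon(\lambda)\pmod2.
\end{equation}

\section{Filtrations and Computations}\label{sec:filt}
In this section we build $X_n$ one row at a time and prove the theorems of Section 2.

\subsection{Adding one row}
Let $W_k$ be the standard module with basis indexed by $k,\dots,n$. Let $Y$ be a $p$-complex of $GL(W_k)$-modules. Define
$$\Phi Y=Y\otimes\F[R^{(r)}_{kj}:k<j\le n,\ 0<r<p],\qquad\partial=\partial_Y+\partial_R-\sum_{j>k}R_{kj}E_{kj},$$
where $\partial_RR^{(r)}_{kj}=R^{(r+1)}_{kj}$ and $E_{kj}$ acts on $Y$. For each $r$ the new variables span a copy of $W_{k+1}$, and $\partial$ commutes with $GL(W_{k+1})$. Formula \eqref{eq:slice} below shows that $\partial^p=0$. The functor $\Phi$ is exact, and it preserves good filtrations by (A).

Put $Y_1=S(W_1)$ with $\partial=0$, and $Y_{k+1}=\Phi Y_k$. Then $Y_{n+1}=X_n$. We also put
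$$K(\lambda,\mu)=(\Phi\nabla_\lambda)^\mu.$$
The Cartan product makes the sum of the $K(\lambda,\mu)$ an algebra.

\begin{lemma}\label{lem:K}
There are multiplicative maps $L((M,\mu)/\lambda)\to K(\lambda,\mu)$. They are stable equivalences when $M\ge\max(\lambda_1,\mu_1)$ and $M\equiv|\lambda|-|\mu|\pmod p$.
\end{lemma}
\begin{proof}
Renumber so that $k=1$ and $W_k=\F^m$. Let $N\subset GL_m$ be the vector group of matrices $g(v)=1+\sum_{j>1}v_jE_{1j}$. Put
$$u_j=y_j/y_1,\qquad B=\F[y_1^{\pm1},\partial y_1,\dots,\partial^{p-1}y_1].$$
Then $P[y_1^{-1}]$ is the polynomial algebra over $B$ on the $\partial^ru_j$, for $j>1$ and $0\le r<p$. The group $N$ translates the $u_j$ and fixes their derivatives. So the maps $x\mapsto g(-u)x$ and $R^{(r)}_{1j}\mapsto\partial^ru_j$ give an isomorphism
\begin{equation}\label{eq:slice}
\Phi Y\otimes B\cong(Y\otimes P[y_1^{-1}])^N.
\end{equation}
It respects products and $GL_{m-1}$, and it respects $\partial$ by the chain rule.

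Take $Y=\nabla_\lambda$. Pass to highest weight vectors of weight $\mu$ and of total degree $d=M+|\mu|-|\lambda|$ in the variables of $P$. By Lemma \ref{lem:hw},
$$K(\lambda,\mu)\otimes B_d\cong\bigcup_{i\ge0}y_1^{-pi}L((M+pi,\mu)/\lambda),$$
where $B_d$ is the part of $B$ of total degree $d$. The required map is obtained by sending $y_1$ to 1 and its derivatives to 0.

If $p\mid d$, then $B_d\to\F$ is an equivalence by Lemma \ref{lem:troesch}. Every reading of $(M,\mu)/\lambda$ is a reading of $(p)/\emptyset$, for which all defects vanish. Adding this shape changes no color. By Theorem \ref{thm:skew}, multiplication by $y_1^p$ is therefore an equivalence at every stage of the union.
\end{proof}

\begin{definition}
Let $Y$ be a finite-dimensional $p$-complex of polynomial modules of one degree, with a good filtration. We call $Y$ \emph{pure} if there are a $p$-core $\tau$ and $e\in\mathbb Z/2$ with the following property. Each $Y^\lambda$ is stably a sum of copies of $\F[-s]$ with $s\equiv e+\epsilon(\lambda)$, and $Y^\lambda\simeq0$ unless $\operatorname{core}\lambda=\tau$.
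\end{definition}

\begin{proposition}\label{prop:pure}
Let $Y$ be pure. Then the parts of $Y\otimes S(\St\otimes W_k)$ and of $\Phi Y$ in each polynomial degree are pure. The filtration of $(\Phi Y)^\mu$ by the $(\Phi Y_{\le\lambda})^\mu$ has quotients $Y^\lambda\otimes K(\lambda,\mu)$, and it splits.
\end{proposition}
\begin{proof}
Suppose that the quotients of a finite filtration are stably sums of copies of $\F[-s]$, with all $s$ of one parity. Then the filtration splits, since there are no nonzero maps $\F[-s]\to\F[1-t]$ for $s\equiv t$.

By (A) and Lemma \ref{lem:hw}, $(Y\otimes S(\St\otimes W_k))^\kappa$ is filtered by the complexes $Y^\lambda\otimes L(\kappa/\lambda)$. By Theorem \ref{thm:skew} and \eqref{eq:parity}, these have parity $e+\epsilon(\kappa)$ and are stably zero unless $\operatorname{core}\kappa=\tau$. This proves the first assertion.

For $\Phi Y$, fix $|\mu|$ and one large $M\equiv|\lambda|-|\mu|$. The quotients are as stated by (A). By Lemma \ref{lem:K}, they have parity $e+\epsilon(M,\mu)$ and are stably zero unless $\operatorname{core}(M,\mu)=\tau$. So the filtration splits.

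Two partitions of the same size have the same core exactly when their squares have the same multiset of contents modulo $p$. Hence the condition $\operatorname{core}(M,\mu)=\tau$ determines $\operatorname{core}\mu$. Rim hooks of $\mu$ are also rim hooks of $(M,\mu)$, so
$$\epsilon(M,\mu)=\epsilon(\mu)+\epsilon(M,\operatorname{core}\mu).$$
The last term is constant, which proves purity.
\end{proof}

\subsection{The basis and the products}
Let $Y$ be a direct sum of pure complexes of $GL(W_k)$-modules, and put $C(Y)=\Phi^{n+1-k}Y$. Apply Proposition \ref{prop:pure} to the last factor $\Phi$, then to the preceding one, and so on. We get a natural filtration of $C(Y)$, indexed by sequences $(\lambda^k,\dots,\lambda^n)$ in the order of Section \ref{sec:patterns}. It splits, and its quotients are
\begin{equation}\label{eq:gr}
Y^{\lambda^k}\otimes K(\lambda^k,\lambda^{k+1})\otimes\dots\otimes K(\lambda^n,\emptyset).
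\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:basis}]
Each $S^qW_1$ is pure. By induction, so is each $Y_k$ in a fixed multidegree $(d_1,\dots,d_k)$. Apply \eqref{eq:gr} to $X_n=C(Y_1)$. Lemma \ref{lem:K} and Theorem \ref{thm:skew}(1) give the stated quotients and degrees. A pattern with $\lambda^{n+1}=\emptyset$ automatically has at most $n+1-k$ rows in $\lambda^k$, so all such patterns occur.

For an algebra $Y$, comparison of weights gives $Y_{\le\lambda}Y_{\le\lambda'}\subset Y_{\le\lambda+\lambda'}$. The induced product on $\bigoplus Y^\lambda\otimes\nabla_\lambda$ is determined by the highest weight spaces. It is thus the product of the $Y^\lambda$ tensored with the Cartan product. By induction our filtration is multiplicative, and the quotients \eqref{eq:gr} multiply factor by factor.

Finally, passing from $n+1$ to $n$ amounts to taking the weight spaces in which the last basis vector does not occur. This operation is exact and takes $\nabla_\lambda$ to $\nabla_\lambda$ or to zero. So the filtrations for different $n$ agree.
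\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:prod}]
Since the quotients multiply factor by factor, the first assertion follows from Lemma \ref{lem:K} and Theorem \ref{thm:skew}(2).

For the second, put $|\gamma|=\sum_k\gamma_k$, and let $\phi(\Lambda)$ be the sum of $|\gamma|^2$ over the columns of $\Lambda$. Replacing two incomparable paths by their maximum and minimum preserves their sum as a sequence of partitions and strictly increases $\sum|\gamma|^2$. Repeating this operation produces a chain. Hence
$$\phi(\Lambda+\Lambda')\ge\phi(\Lambda)+\phi(\Lambda'),$$
with equality exactly when the columns together form a chain. Give $e_\Lambda$ the filtration $(\Lambda,-\phi(\Lambda))$, with such pairs ordered lexicographically. This filtration is multiplicative. In its associated graded algebra, a product is zero if the columns do not form a chain, and otherwise it is given by the first assertion.
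\end{proof}

\subsection{The generators}
Write $Y_k=X_{k-1}\otimes S(D\otimes W_k)$. Here $D$ has one basis vector for the row $(R_{0j})_{j\ge k}$ and one for each row $(R^{(r)}_{ij})_{j\ge k}$ with $0<i<k$. The next lemma plays the part of Steinberg's tensor product theorem.

\begin{lemma}\label{lem:steinberg}
The space $H(Y_k^{\lambda+p\omega_i})$ is spanned by the products $f^pz$ with $f\in S(D\otimes W_k)^{\omega_i}$ and $z\in H(Y_k^\lambda)$.
\end{lemma}
\begin{proof}
The derivation makes $X_{k-1}\otimes D$ an $\alpha_p$-equivariant vector bundle on $\operatorname{Spec}X_{k-1}$. Taking associated bundles gives an exact functor $\Psi(F)=X_{k-1}\otimes F$ from $GL(D)$-modules to multigraded $p$-complexes. By the Cauchy formula, $Y_k^\sigma=\Psi(\nabla_\sigma)$ whenever $\sigma$ has at most $\dim W_k$ rows, and multiplication is the Cartan product. We may assume that $\lambda+p\omega_i$ has at most $\dim D$ rows, since otherwise the space is zero.

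The functor $\Psi$ does not depend on $n$. Taking $n$ large, we see from purity that in each multidegree there is an $e$ with
$$H^s\Psi(\nabla_\sigma)=0\quad\text{unless}\quad s\equiv e+\epsilon(\sigma).$$

Let $F$ be the Frobenius twist of $\bigwedge^iD$. Filter $F$ by its weights and use the tensor identity. In the derived category, $\nabla_\lambda\otimes F$ becomes an iterated extension of the objects $\Rind(\lambda+p\eta)$, where $\eta$ runs through the permutations of $\omega_i$. The last quotient is $\nabla_{\lambda+p\omega_i}$, and the map to it is multiplication by $p$-th powers.

Fact (B) applies to each weight $\lambda+p\eta$, so each nonzero piece is some $\nabla_\sigma[-l]$. Add $p$ to the numbers $\lambda_j-j$ with $\eta_j=1$, in order of increasing $j$. Each move adds a rim $p$-hook, and the leg lengths sum to $l$. Hence $l\equiv\epsilon(\sigma)+\epsilon(\lambda)$. After applying $\Psi$, all the pieces therefore have cohomology of the one parity $e+\epsilon(\lambda)$, and the connecting maps vanish. Thus
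$$H\Psi(\nabla_\lambda\otimes F)\to H\Psi(\nabla_{\lambda+p\omega_i})$$
is surjective. The Lie algebra of $GL(D)$ acts trivially on $F$, so the source is $H(Y_k^\lambda)\otimes F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gen}]
Let $I\subset HX_n$ be the ideal generated by the $b_{ij}$. Let $\Lambda$ be a pattern which is not restricted, so that $\lambda^k=\lambda+p\omega_i$ for some $k,i$ and some partition $\lambda$. We show that $e_\Lambda$ is congruent modulo $I$ to a combination of lower basis elements.

Consider the $p$-complex and the map
$$\widetilde Y=Y_k\otimes S^{>0}(\St\otimes D\otimes W_k)\longrightarrow Y_k,$$
which is multiplicative and sends $\partial^ry\otimes u$ to $\partial^ru$ for $u\in D\otimes W_k$. By Lemma \ref{lem:steinberg}, $H(\widetilde Y^{\lambda^k})\to H(Y_k^{\lambda^k})$ is surjective.

The complex $\widetilde Y$ is a sum of pure complexes, by Proposition \ref{prop:pure} applied once for each basis vector of $D$. The grading of $D$ does no harm. It shifts $S^m(\St\otimes W_k)$ by a multiple of $m$, and only the terms with $p\mid m$ contribute. Since \eqref{eq:gr} is natural, $HC(\widetilde Y)\to HC(Y_k)=HX_n$ is surjective on the quotients indexed by $(\lambda^k,\dots,\lambda^n)$. So its image contains an element of the form $e_\Lambda+(\text{lower terms})$.

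We claim that this image lies in $I$. Let $G$ be the span of the nonconstant monomials in the elements $(y\otimes u)^p$. The quotient $\widetilde Y/(Y_k\otimes G)$ is a free $p$-complex by Lemma \ref{lem:troesch}. The functor $C$ preserves freeness, as one sees by filtering each multidegree by the degree in the added variables. Moreover, the $E_{ij}$ annihilate $G$. Therefore
$$HC(\widetilde Y)=HC(Y_k\otimes G)=HX_n\otimes G.$$
The map to $HX_n$ is multiplication by $p$-th powers, and the claim follows from \eqref{eq:frob}.

Each multidegree contains finitely many patterns. By induction on the order, the restricted patterns span $HX_n/I$. The graded Nakayama lemma gives the first assertion.

Now let $\Lambda\ne0$ be restricted but not primitive. If it is a sum of two nonzero compatible patterns, then $e_\Lambda$ is decomposable modulo lower terms by Theorem \ref{thm:prod}. Otherwise some empty $\lambda^k$ separates $\Lambda$ into two nonzero patterns. In each factor of \eqref{eq:gr} one of the two contributes the unit, so again $e_\Lambda$ is decomposable modulo lower terms. The second assertion follows by the same induction.
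\end{proof}

\subsection{The Cohen--Macaulay property}
We degenerate to face rings, as in the theory of Hodge algebras \cite{DEP}.

\begin{proof}[Proof of Theorem \ref{thm:CM}]
Let $\Delta$ be the order complex of the nonzero paths with $\gamma_k=0$ for $k>n$. Together with zero, these paths form a finite distributive lattice. So $\Delta$ is shellable \cite{Bj}, and the face rings of the stars of its faces are Cohen--Macaulay, all of one dimension.

This dimension is the length of the lattice. If $\gamma<\gamma'$, choose $k$ with $\gamma_k<\gamma'_k$ and $\gamma_k$ as small as possible. Raising $\gamma_k$ by one gives a path. Hence the length is $|\gamma|$ for the largest path, which is the number in the theorem.

For a fixed reading, admissibility and defects depend only on the parts modulo $p$. The empty shape is admissible with zero defects in every reading. It follows that $p\gamma$ is a pattern for every path $\gamma$. Also, if $\gamma$ is comparable with all the columns of $\Lambda$, then $\Lambda$ is a pattern if and only if $\Lambda+p\gamma$ is, and in that case $\Lambda$ is compatible with $p\gamma$.

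The classes $e_{p\gamma}$ lie in $H^{\mathrm{even}}X$, so they make $HX_n$ a module over a polynomial ring $S=\F[z_\gamma]$. By Theorem \ref{thm:prod},
$$\gr HX_n=\bigoplus_\Lambda S\,e_\Lambda,$$
where $\Lambda$ runs through the finitely many patterns in which no column occurs $p$ or more times. The summand $S\,e_\Lambda$ is the face ring of the star of the set of columns of $\Lambda$. Thus $\gr HX_n$ is a finitely generated Cohen--Macaulay $S$-module of the stated dimension.

Filtering the Koszul complex on the $z_\gamma$ gives
$$\dim\operatorname{Tor}_i^S(HX_n,\F)\le\dim\operatorname{Tor}_i^S(\gr HX_n,\F).$$
So $HX_n$ is finitely generated over $S$, and its projective dimension is at most that of $\gr HX_n$. The two modules have the same Hilbert series and hence the same Krull dimension. By the Auslander--Buchsbaum formula, $HX_n$ is Cohen--Macaulay.
\end{proof}

\end{document}
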